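# A well-posed martingale problem for the critical 2d stochastic heat flow, and the nonlinear stochastic heat equation at criticality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the one- and two-particle duality relations determine the law of the critical two-dimensional stochastic heat flow, among continuous measure-valued processes whose mass in small balls decays like a fixed negative power of the logarithm. No flow property, independence or higher moment is assumed. The flow is the member $b=0$ of a family of well-posed martingale problems indexed by $b\ge0$. We show that this family describes the critical limit of the nonlinear stochastic heat equation when $\sigma(u)\ge u$ and $\sigma(u)-u\to b$. We also derive the stochastic heat flow from a particle system with no random environment.

## 1. Introduction

### 1.1 Previous results

Caravenna, Sun and Zygouras [CSZ23] constructed the critical 2d stochastic heat flow (SHF) as a limit of directed polymers. Its moments are given by the delta-Bose gas [BC, GQT]. Tsai [Ts] characterized it among two-parameter flows by independent increments, a Chapman–Kolmogorov equation and the first four moments. He deduced convergence of the mollified linear stochastic heat equation. Surendranath [Su] and Drillick, Hou and Parekh [DHP] enlarged the domain of attraction, the latter to a broad class of linear stochastic flows. All these results rely on linearity.

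Nakashima [Na] found a martingale problem satisfied by the SHF. He observed that it is ill-posed, and left open whether further information, such as fourth moments, makes it well-posed. Chen [Ch] obtained an exact formula for the covariation measure and asked whether it determines the law. Uniqueness is also listed as open in [DHP].

For the nonlinear stochastic heat equation in two dimensions, the limit theorems I know of [DG, Tao, DGr] concern the subcritical regime.

### 1.2 The martingale problem

Let $P_r$ be the heat semigroup of $\frac12\Delta$, on $\mathbb R^2$ or $\mathbb R^4$, and let $p_r$ be its kernel on $\mathbb R^2$. We identify a density with its measure, so $1$ also denotes Lebesgue measure. Spatial norms are written $\|\cdot\|_p$ and probabilistic norms $\|\cdot\|_{L^p}$.

Fix $\theta\in\mathbb R$ and $\varphi\in C_c^+(\mathbb R^2)$. Put
$$j(v)=\int_0^\infty\frac{v^{a-1}e^{\theta a}}{\Gamma(a)}\,da,\qquad h^g_r=4\pi\int_0^r j(v)\,P_{v/2}\big[(P_{r-v}g)^2\big]\,dv .$$
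The function $j$ is locally integrable, and $\int_0^rj\sim1/|\log r|$ as $r\downarrow0$. For $b\ge0$ define
$$V^b_r(\mu,g)=\int_0^r\big\langle (P_u\mu)^2+2bP_u\mu,\;h^g_{r-u}\big\rangle\,du .$$
The variance of the SHF started from $\mu$ and tested against $g$ is $V^0_r(\mu,g)$.

**Definition.** Let $X$ be an adapted, weakly continuous process of finite measures on $\mathbb R^2$ with $X_0=\varphi$. The filtration $(\mathcal F_t)$ satisfies the usual conditions. We say that $X$ solves $\mathrm{MP}(\theta,b)$ if the following hold.

**(M)** For all $t>0$ and $g\in C_b(\mathbb R^2)$, the processes
$$X_s(P_{t-s}g)\qquad\text{and}\qquad X_s(P_{t-s}g)^2+V^b_{t-s}(X_s,g),\qquad 0\le s\le t,$$
are continuous local martingales.

**(R)** Almost surely, for every $T$,
$$\sup_{t\le T}\sup_xX_t(B(x,r))=O(|\log r|^{-22})\qquad(r\downarrow0).$$

The constant in (R) may be random and need not be integrable. Condition (M) alone gives (R) with $1/2$ in place of $22$, because $V^b_r(\mu,1)$ controls the logarithmic energy of $\mu$. The exponent $22$ is not optimized. Uniqueness is proved within the class (R), and I do not know whether (R) can be dropped.

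### 1.3 New results

Let $Z_{s,t}(dx,dy)$ be the SHF with parameter $\theta$, normalized as in [Ts]. For $f\in C_c^+$ put $Y^f_t(dy)=\int f(x)Z_{0,t}(dx,dy)$.

**Theorem 1.** For every $\theta\in\mathbb R$ and $b\ge0$, the problem $\mathrm{MP}(\theta,b)$ has a solution $X^{\theta,b}$. It is unique in law and Markov. For $b=0$ it is the stochastic heat flow $Y^\varphi$. For all $b$ and $f\in C_c^+$, with $M_t=Y^f_t(1)-Y^f_0(1)$,
$$\mathbb E\,e^{-X^{\theta,b}_t(f)}=\mathbb E\exp\Big(-Y^f_t(\varphi)-bM_t-\tfrac{b^2}2\langle M\rangle_t\Big).\tag{1.1}$$

Thus second-order information already gives a well-posed problem. Corollary 3.2 deduces uniqueness for Chen's formulation within the class (R).

For $b>0$ and $\varphi\ne0$, the process is not an SHF with any parameter. Indeed, as $t\downarrow0$,
$$\operatorname{Var}X^{\theta,b}_t(1)\sim\frac{4\pi t}{|\log t|}\int(\varphi^2+2b\varphi).$$

Next, let $\Phi=\varrho*\varrho$, where $\varrho\in C_c^\infty(\mathbb R^2)$ is an even probability density. Let $\xi_\varepsilon$ be Gaussian noise, white in time, with spatial covariance $\Phi_\varepsilon=\varepsilon^{-2}\Phi(\cdot/\varepsilon)$. With $\gamma_E$ denoting Euler's constant, take the critical coupling
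$$\beta_\varepsilon=\frac{2\pi}{|\log\varepsilon|}+\frac{\pi}{|\log\varepsilon|^2}\Big(\theta-2\log2+2\gamma_E+2\iint\Phi(x)\log|x-y|\,\Phi(y)\,dx\,dy\Big).\tag{1.2}$$
Convergence below is in law, in the Skorokhod space of paths of Radon measures with the vague topology.

**Theorem 2.** Let $\sigma$ be Lipschitz on $[0,\infty)$, with $\sigma(0)=0$, $\sigma(u)\ge u$, and $\sigma(u)-u\to b<\infty$ as $u\to\infty$. Then the solution of
$$\partial_tU=\tfrac12\Delta U+\sqrt{\beta_\varepsilon}\,\sigma(U)\,\xi_\varepsilon,\qquad U_0=\varphi,$$
converges to $X^{\theta,b}$ as $\varepsilon\to0$.

The limit therefore retains exactly one number from the nonlinearity. The theorem covers every concave Lipschitz $\sigma$ with $\sigma(0)=0$ and asymptote $u+b$, such as $u+b\tanh u$. Some lower bound on $\sigma$ is needed: if $\sigma$ vanishes on $[0,\|\varphi\|_\infty]$, the solution is deterministic.

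The last result concerns the bosonic pair contact process on $\varepsilon\mathbb Z^2$.

- Initially the occupation numbers $U_0(x)$ are independent Poisson variables with means $\varphi(x)$.
- Each particle jumps to each neighbouring site at rate $\varepsilon^{-2}/2$.
- Each unordered pair of particles at one site creates a particle there at rate $\beta_\varepsilon\varepsilon^{-2}$, and loses one of its members at the same rate.

For this model the coupling is defined by
$$\frac1{\beta_\varepsilon}=\int_{[-\pi,\pi]^2}\frac{(2\pi)^{-2}\,dp}{\varepsilon^2e^\theta+4-2\cos p_1-2\cos p_2}.\tag{1.3}$$
We regard lattice functions as step functions on $\mathbb R^2$.

**Theorem 3.** The occupation field $U_t(x)\,dx$ converges to the stochastic heat flow $Y^\varphi$.

### 1.4 Method

We use the Markov duality method of Corwin, Ghosal, Shen and Tsai [CGST]. One-particle duality identifies the drift. Two-particle duality computes conditional expectations of the quadratic variation and shows that it self-averages in time. In [CGST] this gives convergence to an equation already known to be well-posed. Here the same mechanism proves well-posedness.

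We pair a solution with an independent SHF run in the opposite time direction, as in Mytnik's approach to weak uniqueness [My]. Both measures are singular, so we insert $P_\rho$ between them. The two quadratic variations then fail to cancel. However, two-particle duality shows that their conditional expectations over time blocks of length $\delta\gg\rho$ do cancel, up to a commutator of size $\rho\log^2\rho$.

The block comparison is a Lindeberg argument, as in [CSZ23, Ts]. Tsai suggested that, for flows, two matching moments and a bound on one higher moment could suffice. In our setting, path continuity and (R) supply the higher-order bounds.

## 2. Tools

All times lie in a fixed bounded interval, on which constants may depend. For $u\in(0,1]$ put $\lambda(u)=\log(e/u)$.

### 2.1 Results used

The two-particle delta-Bose semigroup is $Q_r=P_r+W_r$, where $W_r$ has the symmetric nonnegative kernel
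$$W_r(x,x';y,y')=4\pi\!\!\iint\limits_{u+v+w=r}\!\!j(v)\iint p_u(x-z)p_u(x'-z)\,p_{v/2}(z-z')\,p_w(z'-y)p_w(z'-y')\,dz\,dz'\,du\,dv .$$
With $\nu(\mu)=\mu\otimes\mu+b(\mu\otimes1+1\otimes\mu)$, we have $V^b_r(\mu,g)=\langle\nu(\mu),W_rg^{\otimes2}\rangle$.

**(F1)** [GQT] The $n$-particle delta-Bose semigroup $Q^{(n)}_r$ is self-adjoint and locally bounded on $L^2(\mathbb R^{2n})$. Its kernel is translation invariant and dominates the heat kernel, and $Q^{(1)}=P$, $Q^{(2)}=Q$. Under (1.2), the operators
$$H_n=\tfrac12\sum_i\Delta_i+\beta_\varepsilon\sum_{i<j}\Phi_\varepsilon(x_i-x_j)$$
satisfy $H_n\le C_{n,\theta}$ for small $\varepsilon$, and $e^{rH_n}\to Q_r^{(n)}$ strongly.

**(F2)** [Ts] The flow $Z$ is vaguely continuous and has independent increments, and $\mathbb EZ_{s,t}^{\otimes n}$ has density $Q^{(n)}_{t-s}$. For $r<s<t$, the compositions $Z_{r,s}J_mZ_{s,t}$ converge vaguely in probability to $Z_{r,t}$. Here $J_m$ are nonnegative convolution operators converging strongly to the identity on $L^2$.

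**(F3)** [LZ] If $\iota_r$ is the uniform density on a ball of radius $r$, then $\langle\iota_r^{\otimes n},Q^{(n)}_T1\rangle\le|\log r|^{\binom n2+o(1)}$ as $r\downarrow0$.

Two further results are stated where they are used, in §5.2.

### 2.2 Two-particle estimates

We have $(P_wg)^2\le P_w(g^2)$, and $p_{r-v/2}\le2p_r$ for $v\le r$. Hence $P_uh^g_{r-u}\le CP_r(g^2)$, and
$$V^b_r(\mu,g)\le C\Big(r+\int_0^r\|P_u\mu\|_\infty\,du\Big)\,\mu\big(P_r(g^2)\big).\tag{2.1}$$

Since $p_s^2=(4\pi s)^{-1}p_{s/2}$, for bounded $\chi\ge0$ we have
$$V^b_a\big(\chi,p_u(z-\cdot)\big)=\iint\limits_{v+w<a}\frac{j(v)}{u+w}\,P_{\frac{u+v+w}2}\Big[(P_{a-v-w}\chi)^2+2bP_{a-v-w}\chi\Big](z)\,dv\,dw.\tag{2.2}$$
As a function of $z$, this has supremum norm at most $C\lambda(u)$. If $\chi$ is integrable, its $L^1$ norm is also at most $C\lambda(u)$.

Consequently, for $f\in C_c^+$ and $\rho\le1$,
$$\langle Q_a1,\;W_\rho Q_{a'}f^{\otimes2}\rangle\le C\rho\,\lambda(\rho)^2.\tag{2.3}$$
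Indeed, put $d_u(z)=(P_uQ_a1)(z,z)$ and $d'_w(z)=(P_wQ_{a'}f^{\otimes2})(z,z)$. The left side equals $4\pi\iint_{u+v+w=\rho}j(v)\langle d_u,P_{v/2}d'_w\rangle$. By (2.2), $\|d_u\|_\infty\le C\lambda(u)$ and $\|d'_w\|_1\le C\lambda(w)$.

Finally, $\|P_u\mu\|_\infty\le Cu^{-1}\sup_x\mu(B(x,\sqrt u))$. So (R) gives
$$\sup_{t\le T}\sup_{u\le1}\;u\,\lambda(u)^{22}\,\|P_uX_t\|_\infty<\infty\quad\text{a.s.}\tag{2.4}$$
By dominated convergence, weak continuity and (R) therefore imply that $s\mapsto V^b_{t-s}(X_s,g)$ is continuous for $g\in C_b$.

### 2.3 Three lemmas

**Lemma 2.1.** Let $A$ be continuous, adapted and increasing, and let $p\ge1$. Suppose that $\|\mathbb E[A_{v'}-A_v|\mathcal F_v]\|_{L^p}\le w(v'-v)$ for $s\le v<v'\le t$. Then
$$\|A_t-A_s\|_{L^p}\le p\sum_{k\ge0}2^{k/p}\,w\big(2^{-k}(t-s)\big).$$

*Proof.* Let $\Theta_k$ be the maximum of $\mathbb E[A_{v'}-A_v|\mathcal F_v]$ over the $2^k$ dyadic subintervals $[v,v']$ of generation $k$. Then $\|\Theta_k\|_{L^p}\le2^{k/p}w(2^{-k}(t-s))$. Every interval $(v,t]$ is a disjoint union of dyadic intervals, at most one from each generation. Thus $\mathbb E[A_t-A_v|\mathcal F_v]\le\mathbb E[\sum_k\Theta_k|\mathcal F_v]$ for all $v$. The Garsia–Neveu inequality [DM, Ch. VI] gives $\|A_t-A_s\|_{L^p}\le p\|\sum_k\Theta_k\|_{L^p}$. ∎

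**Lemma 2.2.** Let $X$ be a vaguely continuous process of Radon measures with $X_0=\varphi$. Suppose that $\|X_t(g)\|_{L^n}\le C_{n,T}\|g\|_2$ for all $n$, $t\le T$ and $g\ge0$. Suppose also that, for $s<t$ and $g\in C_c^\infty$,
$$\mathbb E[X_t(g)|\mathcal F_s]=X_s(P_{t-s}g),\qquad\operatorname{Var}(X_t(g)|\mathcal F_s)=V^b_{t-s}(X_s,g).\tag{2.5}$$
Then $X$ solves $\mathrm{MP}(\theta,b)$ in the augmented filtration, and the processes in (M) are true martingales.

*Proof.* Integrated over an event of $\mathcal F_s$, the first- and second-moment identities in (2.5) become identities between positive measures on $\mathbb R^2$ and symmetric positive measures on $\mathbb R^4$. These measures are finite because $V_t^b(\varphi,1)<\infty$. So (2.5) holds for bounded Borel $g$, and its first part holds for all $g\ge0$.

With $\chi(x)=\cosh x_1+\cosh x_2$, the process $e^{-t/2}X_t(\chi)$ is a nonnegative martingale. It is locally bounded along rational times, hence at all times by lower semicontinuity. Vague continuity thus improves to weak continuity.

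To prove (R), note that Cauchy–Schwarz gives, for $u\le1$,
$$\mathbb E\|P_uX_t\|_n^n\le\int(P_{t+u}\varphi(x))^{1/2}\big(\mathbb E(P_uX_t(x))^{2n-1}\big)^{1/2}dx\le Cu^{-n/2}.$$
On $[iu,(i+1)u]$, the process $N_s=\|P_{(i+2)u-s}X_s\|_n$ is a lower semicontinuous submartingale, and $\|P_{3u}X_s\|_\infty\le Cu^{-1/n}N_s$. Doob's inequality and a sum over $i$ give
$$\Big\|\sup_{s\le T}\|P_{3u}X_s\|_\infty\Big\|_{L^n}\le Cu^{-1/2-2/n}.$$
Take $n=16$ and sum over dyadic $u$. Almost surely $\sup_{s\le T}\|P_uX_s\|_\infty=O(u^{-3/4})$, so $X_s(B(x,r))=O(r^{1/2})$ uniformly in $s\le T$ and $x$. This proves (R).

The processes in (M) are martingales by (2.5), and are continuous by §2.2. They therefore remain martingales after augmentation. ∎

**Lemma 2.3.** The process $Y=Y^f$ solves $\mathrm{MP}(\theta,0)$ from $f$, with true martingales. Moreover, for $u\le1$,
$$\|P_uY_r(x)\|_{L^4}^2\le C\lambda(u)^5e^{-|x|}.\tag{2.6}$$

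*Proof.* The moment hypothesis of Lemma 2.2 follows from (F1) and (F2). The variables $(Z_{0,s}J_mZ_{s,t})(f\otimes g)$ have fourth moments
$$\langle f^{\otimes4},Q_s^{(4)}J_m^{\otimes4}Q^{(4)}_{t-s}g^{\otimes4}\rangle\le C,$$
so they converge to $Y_t(g)$ in $L^2$. By (F2), $Z_{s,t}$ is independent of $(Y_r)_{r\le s}$. Hence their conditional $n$-th moments, for $n=1,2$, are $Y_s^{\otimes n}(J_m^{\otimes n}Q^{(n)}_{t-s}g^{\otimes n})$. These converge in $L^1$, since $\mathbb EY_s^{\otimes n}$ has an $L^2$ density. This proves (2.5) with $b=0$.

By (F1), $Q_r^{(5)}1$ increases with $r$. Also, $p_u$ is dominated by a combination of translates of $\iota_{\sqrt u}$ with bounded total weight. So (F3) gives $\mathbb E(P_uY_r(x))^5\le C\lambda(u)^{11}$. Now use $\|\cdot\|_{L^4}\le\|\cdot\|_{L^1}^{1/16}\|\cdot\|_{L^5}^{15/16}$ and the Gaussian decay of $\mathbb EP_uY_r=P_{u+r}f$. ∎

## 3. Uniqueness

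Fix $0\le s<t$ and $f\in C_c^+$, and let $Y=Y^f$ have filtration $(\mathcal G_r)$. For large $n$ put
$$\delta=\frac{t-s}n,\qquad\ell=\lambda(\delta),\qquad\rho=\delta\ell^{-3},\qquad t_k=s+k\delta,\qquad r_k=(n-k)\delta .$$
Note that $\ell\le\lambda(\rho)\le C\ell$. Define
$$c_k=\tfrac{b^2}2V^0_\delta(Y_{r_{k+1}},1),\qquad\Gamma_k=\sum_{i=k}^{n-1}c_i,$$
$$\Psi_n(\mu)=\mathbb E\exp\Big(b\!\int\! f-(\mu+b)(P_\rho Y_{t-s})-\Gamma_0\Big).$$
The functions $\Psi_n$ are uniformly bounded and are defined from the SHF alone.

**Proposition 3.1.** If $X$ solves $\mathrm{MP}(\theta,b)$ and $H$ is bounded and $\mathcal F_s$-measurable, then
$$\mathbb E\big[He^{-X_t(f)}\big]=\lim_{n\to\infty}\mathbb E\big[H\,\Psi_n(X_s)\big].$$

*Proof.* Take $Y$ independent of $\mathcal F_\infty$, and assume $|H|\le1$.

**Step 1: localization.** The functional
$$\kappa(\mu)=\mu(1)+\sup_{u\le1}u\lambda(u)^{22}\|P_u\mu\|_\infty$$
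is weakly lower semicontinuous. For $K\ge\kappa(\varphi)$, let $\tau=\inf\{v:\kappa(X_v)>K\}$. This is a stopping time, and $\kappa(X_v)\le K$ for all $v\le\tau$. By (2.4), $\mathbb P(\tau\le t)\to0$ as $K\to\infty$. From now on constants may depend on $K$.

By (2.1),
$$V_r^b(X_v,g)\le C\lambda(r\wedge1)^{-21}\,X_v\big(P_r(g^2)\big)\qquad(v\le\tau).\tag{3.1}$$
In particular, the processes in (M) stopped at $\tau$ are bounded martingales.

Let $\hat X_v=P_{v-v\wedge\tau}X_{v\wedge\tau}$, which follows the heat equation after $\tau$. For $v<v'$ we get $\mathbb E[\hat X_{v'}(g)|\mathcal F_v]=\hat X_v(P_{v'-v}g)$ and
$$\operatorname{Var}(\hat X_{v'}(g)|\mathcal F_v)=\mathbf 1_{\tau>v}V^b_{v'-v}(X_v,g)-\mathbb E\big[\mathbf 1_{v<\tau<v'}V^b_{v'-\tau}(X_\tau,g)\,\big|\,\mathcal F_v\big].\tag{3.2}$$
Taking expectations in the stopped second martingale gives, for $v\le v'$,
$$\mathbb E\big[\hat X_v(P_{v'-v}g)^2+V^b_{v'-v\wedge\tau}(X_{v\wedge\tau},g)\big]=\varphi(P_{v'}g)^2+V^b_{v'}(\varphi,g).\tag{3.3}$$

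For $v'=v$, each term of (3.3) is a finite symmetric positive measure evaluated at $g^{\otimes2}$. Such test functions determine the measure, so
$$\mathbb E[\mathbf 1_{\tau>v}X_v^{\otimes2}]\le P_v\varphi^{\otimes2}+W_v\nu(\varphi)$$
as measures. Using also (2.2), we obtain
$$\mathbb E\big[\mathbf 1_{\tau>v}\,\nu(X_v)\big]\le C\,Q_v1,\qquad\mathbb E\big[\mathbf 1_{\tau>v}\|P_\rho X_v\|_2^2\big]\le C\ell.\tag{3.4}$$

Next take $g=1$ in (3.3) and subtract the case $v'=v$. The function $r\mapsto V_r^b(\mu,1)$ is increasing, and it is Lipschitz when $\mu=\varphi$. Hence
$$\mathbb E\big[\mathbf 1_{\tau>v}V^b_{v'-v}(X_v,1)\big]\le V^b_{v'}(\varphi,1)-V^b_v(\varphi,1)\le C(v'-v).\tag{3.5}$$

**Step 2: interpolation.** Put
$$S_k=(\hat X_{t_k}+b)(P_\rho Y_{r_k}),\qquad I_k=\mathbf 1_{\tau>t_k},\qquad\mathcal H_k=\mathcal F_{t_k}\vee\mathcal G_{r_{k+1}},$$
$$g_k=P_\rho Y_{r_{k+1}},\qquad\psi_k=P_\rho\hat X_{t_k}.$$
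Define
$$B_k=(\hat X_{t_k}+b)(P_\delta g_k)=Y_{r_{k+1}}(P_\delta\psi_k+b),\qquad D_k=S_{k+1}-B_k,\qquad D_k'=S_k-B_k.$$
The variables $H,I_k,B_k,c_k,\Gamma_{k+1}$ are $\mathcal H_k$-measurable. Given $\mathcal H_k$, both $D_k$ and $D_k'$ have mean zero. Call their conditional variances $a_k$ and $a_k'$. Then $a_k'=V^0_\delta(Y_{r_{k+1}},\psi_k+b)\ge2c_k$.

Taylor's formula for $e^{-x}$ on $[0,\infty)$ gives
$$\big|\mathbb E[e^{-S_{k+1}}-e^{-c_k-S_k}|\mathcal H_k]\big|\le|a_k-a_k'+2c_k|+c_ka_k'+\mathbb E\big[|D_k|^3+|D_k'|^3\,\big|\,\mathcal H_k\big].\tag{3.6}$$
We show that the right side, multiplied by $I_k$ and summed over $k$, has expectation $O(1/\ell)$.

**Step 3: the variances cancel.** Let
$$R_k=\mathbf 1_{t_k<\tau<t_{k+1}}V^b_{t_{k+1}-\tau}(X_\tau,g_k).$$
By (3.1), (2.6) and independence, $\sum_k\mathbb ER_k\le C\ell^{-21}\ell^5$.

On $\{\tau>t_k\}$ we have $(\psi_k+b)^{\otimes2}-b^2=P_\rho\nu(X_{t_k})$. So (3.2) gives
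$$a_k-a_k'+2c_k=\big\langle\nu(X_{t_k}),\,(W_\delta P_\rho-P_\rho W_\delta)\,Y_{r_{k+1}}^{\otimes2}\big\rangle-\mathbb E[R_k|\mathcal H_k].$$
Because $Q_\delta Q_\rho=Q_\rho Q_\delta$,
$$W_\delta P_\rho-P_\rho W_\delta=W_\rho Q_\delta-Q_\delta W_\rho ,$$
and both products on the right have nonnegative kernels. By independence, (3.4) and (2.3),
$$\mathbb E\big[I_k|a_k-a_k'+2c_k|\big]\le C\big\langle Q_{t_k}1,(W_\rho Q_\delta+Q_\delta W_\rho)Q_{r_{k+1}}f^{\otimes2}\big\rangle+\mathbb ER_k\le C\delta/\ell+\mathbb ER_k.$$

**Step 4: the increment of $Y$.** Let $\psi\in C_b\cap L^2$ be deterministic. Minkowski's inequality and (2.6) give
$$\|V_r^0(Y_v,\psi+b)\|_{L^2}\le Cr\lambda(r)^5(1+\|\psi\|_2^2)\qquad(r\le1).\tag{3.7}$$
Apply Lemma 2.1 with $p=2$ to the bracket of $v\mapsto Y_v(P_{r_k-v}\psi+b)$ on $[r_{k+1},r_k]$. The increment of this bracket has $L^2$ norm at most $C\delta\ell^5(1+\|\psi\|_2^2)$. The Burkholder–Davis–Gundy (BDG) inequality yields
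$$\mathbb E\big[|D_k'|^3\,\big|\,\mathcal F_\infty\big]\le C\big(\delta\ell^5(1+\|\psi_k\|_2^2)\big)^{3/2}.$$
On $\{\tau>t_k\}$ we have $\delta\|\psi_k\|_2^2\le\delta K^2\rho^{-1}\ell^{-22}=K^2\ell^{-19}$. Combining this with (3.4),
$$\mathbb E\big[I_k|D_k'|^3\big]\le C\delta\,\ell^{15/2}\,\ell^{-19/2}\,\ell=C\delta/\ell .$$
Also, (3.7), Cauchy–Schwarz and (3.4) give $\mathbb E[I_kc_ka_k']\le C\delta^2\ell^{11}$.

**Step 5: the increment of $X$.** Condition on $Y$. On $[t_k,t_{k+1}]$, let $A$ be the bracket of $\hat X_v(P_{t_{k+1}-v}g_k)$, with $A_{t_k}=0$. Let $N_v=\hat X_v(P_{t_{k+1}-v}(g_k^2))$, a continuous process. By (3.2) and (3.1),
$$\mathbb E[A_{t_{k+1}}-A_v\,|\,\mathcal F_v,Y]\le C\ell^{-21}N_v.$$
Since $A_{t_{k+1}}^2=2\int(A_{t_{k+1}}-A_v)\,dA_v$, BDG and optional projection give
$$\mathbb ED_k^4\le C\ell^{-21}\,\mathbb E\int_{t_k}^{t_{k+1}}N_v\,dA_v .$$

Take partitions $(v_i)$ of this interval with mesh tending to zero. By Fatou's lemma and (3.2), the last expectation is at most
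$$\liminf\sum_i\mathbb E\Big[\mathbf 1_{\tau>v_i}\,N_{v_i}\,V^b_{v_{i+1}-v_i}\big(X_{v_i},P_{t_{k+1}-v_{i+1}}g_k\big)\Big].$$
Each product $N\cdot V$ here is the integral of a function of the form $P_w(g_k^2)(x)\,(P_{w'}g_k(x'))^2$ against a positive measure. That measure depends only on $X$, and its total mass is $X_{v_i}(1)\,V^b_{v_{i+1}-v_i}(X_{v_i},1)$. By Jensen, Cauchy–Schwarz and (2.6), the expectation of the integrand over $Y$ is at most $\sup_x\mathbb Eg_k(x)^4\le C\ell^{10}$.

By (3.5), the sum is therefore at most $C\ell^{10}\delta$, and $\mathbb ED_k^4\le C\delta\ell^{-11}$. Similarly, (3.2), (2.6) and (3.5) give $\mathbb ED_k^2\le C\delta\ell^5$. Cauchy–Schwarz now gives $\mathbb E|D_k|^3\le C\delta\ell^{-3}$.

**Step 6: conclusion.** By (3.6) and Steps 3–5,
$$\Big|\mathbb E\Big[H\sum_{k=0}^{n-1}I_k\big(e^{-S_{k+1}-\Gamma_{k+1}}-e^{-S_k-\Gamma_k}\big)\Big]\Big|\le C/\ell .$$
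The sum telescopes up to the first $k$ with $t_k\ge\tau$, so it lies in $[-1,1]$. On $\{\tau>t\}$ it equals
$$e^{-X_t(P_\rho f)-b\int f}-e^{-(X_s+b)(P_\rho Y_{t-s})-\Gamma_0}.$$
Therefore
$$\big|\mathbb E[He^{-X_t(P_\rho f)}]-\mathbb E[H\Psi_n(X_s)]\big|\le e^{b\int f}\big(C/\ell+2\,\mathbb P(\tau\le t)\big).$$
Let $n\to\infty$ and then $K\to\infty$. ∎

**Proof of Theorem 1, except existence for $b>0$.** Take $H=\exp(-\sum_iX_{s_i}(f_i))$ with $s_1<\dots<s_m=s$. Proposition 3.1 determines the joint law at times $s_1,\dots,s_m,t$ from the joint law at times $s_1,\dots,s_m$. Uniqueness follows by induction, starting from $X_0=\varphi$.

The proposition also shows that $\mathbb E[e^{-X_t(f)}|\mathcal F_s]$ is a weak $L^2$ limit of functions of $X_s$. This gives the Markov property. Lemma 2.3 identifies the solution when $b=0$.

For (1.1), take $s=0$ and $H=1$. Let $\Delta_i$ be the increment of $\langle M\rangle$ over $[i\delta,(i+1)\delta]$. Then
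$$\Gamma_0-\tfrac{b^2}2\langle M\rangle_t=\tfrac{b^2}2\sum_i\big(\mathbb E[\Delta_i|\mathcal G_{i\delta}]-\Delta_i\big).$$
The summands are orthogonal. By Step 4, the second moment of this difference is at most $Cn\delta^2\ell^{10}\to0$. Also $\varphi(P_\rho Y_t)\to Y_t(\varphi)$. Bounded convergence gives (1.1). ∎

Existence for $b>0$ will follow from Theorem 2, whose proof uses only uniqueness.

We now turn to Chen's formulation [Ch]. It consists of the heat equation driven by a continuous orthogonal martingale measure $\mathsf M$, together with a formula for its covariation measure $q$. Write the equation in mild form, test the formula against $(P_{t-s}g)^2$, and perform the deterministic integrals first. The result is
$$\begin{aligned}X_t(g)&=\varphi(P_tg)+\int_0^t\!\!\int P_{t-s}g\,d\mathsf M,\\ \int_0^t\!\!\int(P_{t-s}g)^2\,dq&=\varphi^{\otimes2}(W_tg^{\otimes2})+2\int_0^t\!\!\int X_s\big(W_{t-s}g^{\otimes2}(x,\cdot)\big)\,\mathsf M(ds,dx).\end{aligned}\tag{3.8}$$

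**Corollary 3.2.** A weakly continuous process of finite measures that satisfies (R), and satisfies (3.8) for all $t$ and $g\in C_b$, has the law of $Y^\varphi$.

*Proof.* For $F=g^{\otimes2}$, Itô's formula and (3.8) give
$$X_s^{\otimes2}(F)=\varphi^{\otimes2}(Q_sF)+2\int_0^s\!\!\int X_v\big(Q_{s-v}F(x,\cdot)\big)\,\mathsf M(dv,dx).$$
A monotone class argument extends this to bounded symmetric $F$. Truncation extends it to $F=Q_{t-s}g^{\otimes2}$. Both steps use dominated convergence for stochastic integrals, with dominating integrand a multiple of $X_v(Q_{t-v}1(x,\cdot))$. This integrand is admissible by (3.8) with $g=1$.

Since $Q_{s-v}Q_{t-s}=Q_{t-v}$, the continuous process $s\mapsto X_s^{\otimes2}(Q_{t-s}g^{\otimes2})$ is a local martingale. Thus (M) holds with $b=0$. ∎

## 4. A convergence criterion

Put $L_rg=\int_0^rP_{r-w}h_w^g\,dw\in L^2$. Then
$$\mu(P_rg)^2+V^b_r(\mu,g)=\mu^{\otimes2}(Q_rg^{\otimes2})+2b\,\mu(L_rg).$$

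**Proposition 4.1.** Let $X_t^\varepsilon=U_t(x)\,dx$ be adapted càdlàg processes with $U\ge0$ and $X_0^\varepsilon\to\varphi$ in probability. Assume the following for all $n$, $T$, $s<t\le T$ and $g\in C_c^\infty$.

**(i)** $\limsup_{\varepsilon\to0}\sup_{t\le T}\|\mathbb EU_t^{\otimes n}\|_2<\infty$.

**(ii)** Up to errors tending to zero in $L^1$,
$$\mathbb E[X^\varepsilon_t(g)|\mathcal F_s]=X^\varepsilon_s(P_{t-s}g),\qquad\mathbb E[X^\varepsilon_t(g)^2|\mathcal F_s]=(X^\varepsilon_s)^{\otimes2}(Q_{t-s}g^{\otimes2})+2bX^\varepsilon_s(L_{t-s}g).$$

**(iii)** $X^\varepsilon_t(g)=X^\varepsilon_0(g)+\int_0^tX_v^\varepsilon(\tilde g_\varepsilon)\,dv+M^\varepsilon_t$, where $\|\tilde g_\varepsilon\|_2\le C$. The square-integrable martingale $M^\varepsilon$ has jumps uniformly $o(1)$ and a continuous predictable bracket, and for small $\varepsilon$
$$\big\|\mathbb E[\langle M^\varepsilon\rangle_t-\langle M^\varepsilon\rangle_s|\mathcal F_s]\big\|_{L^4}\le C(t-s)^{1/2}.$$

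Then $\mathrm{MP}(\theta,b)$ has a solution, and $X^\varepsilon$ converges to it.

*Proof.* Applying (i) with $mn$ particles gives, for small $\varepsilon$,
$$\|(X_t^\varepsilon)^{\otimes m}(F)\|_{L^n}\le C_{m,n}\|F\|_2.\tag{4.1}$$
Lemma 2.1 gives $\mathbb E(\langle M^\varepsilon\rangle_t-\langle M^\varepsilon\rangle_s)^4\le C(t-s)^2$. So the brackets are tight with continuous limits. Since the jumps vanish, the same holds for $M^\varepsilon$ [JS, VI.4.13 and VI.3.26]. The drift terms are tight by (4.1). Hence $X^\varepsilon$ is tight and its limit points are vaguely continuous.

By Fatou's lemma, any limit point $X$ satisfies (4.1). Multiply (ii) by a bounded continuous functional of the path up to time $s$, and take expectations. By (4.1), the variables involved are uniformly integrable. Also by (4.1), the functions $P_rg$, $Q_rg^{\otimes2}$ and $L_rg$ may be approximated in $L^2$ by continuous compactly supported functions, with errors uniform in $\varepsilon$.

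So $X$ satisfies (2.5). By Lemma 2.2 it solves $\mathrm{MP}(\theta,b)$, and uniqueness gives convergence. ∎

## 5. The two models

Write $\beta=\beta_\varepsilon$. On the lattice, $\Delta$ is the discrete Laplacian of mesh $\varepsilon$, each site has measure $\varepsilon^2$, and $\Phi_\varepsilon=\varepsilon^{-2}\mathbf 1_{\{0\}}$. The formula in (F1) then defines $H_n$ for both models. Write $\Phi_{ij}=\Phi_\varepsilon(x_i-x_j)$.

### 5.1 An energy estimate

**Lemma 5.1.** In both models $e^{rH_2}\to Q_r$ strongly, and for small $\varepsilon$
$$H_n+\beta^2\sum_{i<j}\Phi_{ij}\le C_n.\tag{5.1}$$
Lattice semigroups and resolvents are extended by zero on the orthogonal complement of the step functions.

*Proof.* In the continuum, $\beta+\beta^2$ is at most the coupling (1.2) with parameter $\theta+4\pi+1$ when $\varepsilon$ is small. So both claims follow from (F1).

On the lattice we follow the resolvent method of [DFT, GQT]. On the torus $[-\pi/\varepsilon,\pi/\varepsilon]^2$ put $\omega(p)=\varepsilon^{-2}\sum_{i=1}^2(1-\cos\varepsilon p_i)\ge c|p|^2$, and
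$$\gamma(z,k)=\int\frac{(2\pi)^{-2}\,dp}{z+\omega(k/2+p)+\omega(k/2-p)}.$$
By (1.3), $\beta^{-1}=\gamma(e^\theta,0)$. The quantity $\omega(k/2+p)+\omega(k/2-p)-2\omega(p)$ is bounded in absolute value by $|k|^2/4$ and converges to $|k|^2/4$. Dominated convergence gives
$$\beta^{-1}-\gamma(z,k)\longrightarrow\frac{\log(z+|k|^2/4)-\theta}{4\pi}.\tag{5.2}$$

Let $G=(z-\frac12\sum_i\Delta_i)^{-1}$. For a pair $\alpha=\{i,j\}$, let $S_\alpha$ be restriction to $\{x_i=x_j\}$, so that $S_\alpha^*S_\alpha=\Phi_{ij}$. The operator $S_\alpha GS_\alpha^*$ is convolution with a nonnegative kernel, and its norm is $\gamma(z,0)$.

For $\alpha\ne\alpha'$ we claim that $\|S_\alpha GS_{\alpha'}^*\|\le C$, uniformly in $z>0$ and $\varepsilon$. For $\alpha=\{1,2\}$ and $\alpha'=\{1,3\}$, the bilinear form is bounded by
$$C\int\frac{|\hat F(p_1+p_2,p_3,\dots)|\;|\hat F'(p_1+p_3,p_2,\dots)|}{|p_2|^2+|p_3|^2}\,dp_1\cdots dp_n .$$
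Fix $p_1+p_2+p_3$ and the momenta $p_i$ with $i>3$. The first factor is then a function of $p_3$, and the second a function of $p_2$. The kernel $(|p_2|^2+|p_3|^2)^{-1}$ is bounded on $L^2(\mathbb R^2)$, by Schur's test with weight $|p|^{-1}$. Cauchy–Schwarz in the fixed variables proves the claim. For $\alpha'=\{3,4\}$, fix $p_1+p_2$, $p_3+p_4$ and the remaining momenta instead.

Thus the block operator $(S_\alpha GS_{\alpha'}^*)_{\alpha,\alpha'}$ has norm at most $\gamma(z,0)+C_n$. By (5.2), for a large fixed $z$ and small $\varepsilon$ this is at most $\beta^{-1}-1\le(\beta+\beta^2)^{-1}$. Hence $(\beta+\beta^2)\sum_\alpha S_\alpha^*S_\alpha\le G^{-1}$, which is (5.1).

For $n=2$,
$$(z-H_2)^{-1}=G+GS^*(\beta^{-1}-SGS^*)^{-1}SG .$$
In Fourier variables, $G$, $SG$ and $GS^*$ are uniformly bounded and converge strongly to their continuum versions. This follows by dominated convergence, since $(1+|p|^2)^{-1}\in L^2(\mathbb R^2)$. The middle factor is the multiplier $(\beta^{-1}-\gamma(z,k))^{-1}$. It is uniformly bounded for large $z$ and converges by (5.2).

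Since $\int_0^\infty e^{-zv}j(v)\,dv=(\log z-\theta)^{-1}$, the limiting resolvent is the Laplace transform of $Q_r$. Strong resolvent convergence and (5.1) give convergence of the semigroups. ∎

**Lemma 5.2.** If $\partial_rF=H_nF+\beta\sum_{i<j}\Phi_{ij}G_{ij}$ in the mild sense, then for $t\le T$
$$\sup_{r\le t}\|F_r\|_2^2+\beta^2\sum_{i<j}\int_0^t\!\!\int\Phi_{ij}F^2\le C_{n,T}\Big(\|F_0\|_2^2+\sum_{i<j}\int_0^t\!\!\int\Phi_{ij}G_{ij}^2\Big).$$

*Proof.* By (5.1) and $2\beta FG\le\beta^2F^2+G^2$,
$$\partial_r\|F\|_2^2\le2C_n\|F\|_2^2-\beta^2\sum\int\Phi_{ij}F^2+\sum\int\Phi_{ij}G_{ij}^2.$$
Apply Gronwall's inequality. ∎

For a function $F(x,y)$ define $(\mathcal TF)(x)=\beta\int\Phi_\varepsilon(x-y)F(x,y)\,dy$. Jensen's inequality gives $\|\mathcal TF\|_2^2\le\beta^2\int\Phi_{12}F^2$. For $g\in C_c^\infty$, replaced on the lattice by its cell averages, let
$$\bar F_r=\int_0^re^{wH_2}\big(\beta\Phi_{12}|g|^{\otimes2}\big)\,dw\ge0.$$
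Lemma 5.2 gives
$$\|\bar F_r\|_2^2+\int_0^r\|\mathcal T\bar F_w\|_2^2\,dw\le Cr.\tag{5.3}$$

### 5.2 Proof of Theorem 2

We use two further known results.

**(F4)** [CK] Consider two stochastic heat equations with the same noise $\xi_\varepsilon$ and the same nonnegative initial data. Suppose their noise coefficients are Lipschitz, vanish at zero, and satisfy $\sigma_1\ge\sigma_2\ge0$ on $[0,\infty)$. Then the solutions are nonnegative and $\mathbb Ee^{-U^1_t(x)}\ge\mathbb Ee^{-U^2_t(x)}$.

**(F5)** [CSZ17] For $a\in(0,1)$, consider the linear equation with coupling $2\pi a/|\log\varepsilon|$ and initial data $1$. At each fixed $(t,x)$ with $t>0$, its solution converges in law to $\exp(\varsigma\mathcal N-\varsigma^2/2)$. Here $\mathcal N$ is standard normal and $\varsigma^2=-\log(1-a)$.

Put $\zeta(u)=\sigma(u)-u$, so that $0\le\zeta(u)\le C(u\wedge1)$. Define
$$\Xi_t(x,y)=\sigma(U_t(x))\sigma(U_t(y))-U_t(x)U_t(y).$$
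Then
$$0\le\Xi_t(x,y)\le C\big(U_t(x)+U_t(y)\big).\tag{5.4}$$
We verify the conditions of Proposition 4.1.

**Condition (i).** By Itô's formula, $m_n=\mathbb EU_t^{\otimes n}$ satisfies the equation of Lemma 5.2, with
$$G_{ij}=\mathbb E\Big[\Xi_t(x_i,x_j)\prod_{l\ne i,j}U_t(x_l)\Big].$$
For fixed $\varepsilon$, all terms are in $L^2$, because Gronwall's inequality gives $m_n\le C_\varepsilon(P_t\varphi)^{\otimes n}$. By (5.4) and $\int\Phi_\varepsilon=1$, we have $\int\Phi_{ij}G_{ij}^2\le C\|m_{n-1}\|_2^2$. Induction on $n$ proves (i).

**Condition (iii).** For $F_r=e^{rH_2}F_0$, the conditional form of the two-particle equation is the duality relation
$$\mathbb E[\langle U_t^{\otimes2},F_0\rangle|\mathcal F_s]=\langle U_s^{\otimes2},F_{t-s}\rangle+\int_s^t\big\langle\beta\Phi_{12}F_{t-v},\,\mathbb E[\Xi_v|\mathcal F_s]\big\rangle\,dv.\tag{5.5}$$
Take $\tilde g_\varepsilon=\frac12\Delta g$. The martingale $M^\varepsilon$ is continuous, and its bracket grows at rate at most $C\langle U_t^{\otimes2},\beta\Phi_{12}|g|^{\otimes2}\rangle$. Integrate (5.5) in $t$ and use (5.4). With $r=t-s$,
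$$\mathbb E[\langle M^\varepsilon\rangle_t-\langle M^\varepsilon\rangle_s|\mathcal F_s]\le C\langle U_s^{\otimes2},\bar F_r\rangle+C\Big\langle U_s,\int_0^rP_{r-w}\mathcal T\bar F_w\,dw\Big\rangle .$$
Now (4.1) and (5.3) give (iii).

**Replacement of the nonlinearity.** Let
$$e_t(x,y)=\mathbb E\big|\Xi_t(x,y)-b(U_t(x)+U_t(y))\big|.$$
We claim that
$$\int_0^T\!\!\int\Phi_{12}\,e_t^2\longrightarrow0.\tag{5.6}$$

Fix $t>0$. First we show that $U_t(x)\to0$ in probability, uniformly in $x$. By (F4), (F5) and $\varphi\le\|\varphi\|_\infty$,
$$\liminf_{\varepsilon\to0}\inf_x\mathbb Ee^{-U_t(x)}\ge\mathbb E\exp\big(-\|\varphi\|_\infty e^{\varsigma\mathcal N-\varsigma^2/2}\big).$$
The right side tends to $1$ as $a\uparrow1$.

Second, we show that $\mathbb E|U_t(x)-U_t(y)|\to0$ uniformly over $x-y\in\operatorname{supp}\Phi_\varepsilon$. Let $r=A\varepsilon^2$. Since $\sigma(u)\le Cu$ and $\Phi_\varepsilon\le C\varepsilon^{-2}$, iterating the mild equation gives
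$$\mathbb E[U_t(x)^2|\mathcal F_{t-r}]\le e^{CA\beta}\,(P_rU_{t-r}(x))^2.$$
Hence $\mathbb E|U_t(x)-P_rU_{t-r}(x)|\le(e^{CA\beta}-1)^{1/2}\|\varphi\|_\infty$. Also,
$$\mathbb E|P_rU_{t-r}(x)-P_rU_{t-r}(y)|\le\|\varphi\|_\infty\|p_r(x-\cdot)-p_r(y-\cdot)\|_1\le CA^{-1/2}.$$
Let $\varepsilon\to0$ and then $A\to\infty$.

Now write $U=U_t(x)$ and $U'=U_t(y)$. Then
$$\Xi-b(U+U')=U(\zeta(U)-b)+U'(\zeta(U')-b)+\zeta(U)\zeta(U')-(U-U')\big(\zeta(U)-\zeta(U')\big).$$
For each $\eta>0$ we have $u|\zeta(u)-b|\le\eta u+C_\eta(u\wedge1)$. Moreover $\mathbb EU\le\|\varphi\|_\infty$ and $\zeta(u)\le C(u\wedge 1)$. The two facts just proved show that $e_t\to0$ uniformly on the support of $\Phi_{12}$. Since $e_t(x,y)\le C(P_t\varphi(x)+P_t\varphi(y))$, dominated convergence gives (5.6).

**Condition (ii).** The first identity is exact. For the second, take $F_0=g^{\otimes2}$ in (5.5) and put $r=t-s$. By Lemma 5.1 and (4.1), we may replace $F_r$ by $Q_rg^{\otimes2}$ in the first term.

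Lemma 5.2 gives $\beta^2\int_0^r\!\int\Phi_{12}F^2\le C$. By Cauchy–Schwarz and (5.6), the last term of (5.5) equals
$$2b\Big\langle U_s,\int_0^rP_{r-w}\mathcal TF_w\,dw\Big\rangle$$
up to an error tending to zero in $L^1$.

The functions $\mathcal TF$ are bounded in $L^2([0,r]\times\mathbb R^2)$. To identify their weak limit, test
$$(\partial_w-\tfrac12\Delta)F=\beta\Phi_{12}F$$
against $\chi\in C_c^\infty((0,r)\times\mathbb R^4)$. The right side gives $\iint\mathcal TF_w(x)\chi(w,x,x)\,dx\,dw+O(\varepsilon)$. The left side converges by Lemma 5.1. By the formula for $W$,
$$(\partial_w-\tfrac12\Delta)Q_wg^{\otimes2}=h_w^g(x)\,\delta_0(x-y).$$
Hence $\mathcal TF\to h^g$ weakly.

It remains to show that
$$\Big\langle P_s\varphi,\;\Big|\int_0^rP_{r-w}(\mathcal TF_w-h^g_w)\,dw\Big|\Big\rangle\to0.$$
The part of the integral with $w>r-\eta$ has $L^2$ norm $O(\sqrt\eta)$. The rest tends to zero pointwise and boundedly, by weak convergence. This proves (ii), and hence Theorem 2. ∎

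Taking $\sigma(u)=u+b\tanh u$ completes the proof of Theorem 1.

### 5.3 Proof of Theorem 3

The total number $N$ of particles is a time-changed symmetric random walk with jump rate at most $C_\varepsilon N^2$, absorbed at $N\le1$. So it does not explode, and all its moments are finite.

For $x=(x_1,\dots,x_n)$, let $k_z$ be the number of coordinates equal to $z$. Let $m_n(t,x)=\mathbb E\prod_z(U_t(z))_{k_z}$, where $(u)_k$ is the falling factorial. Independent random walks act on these moments by $\frac12\sum_i\Delta_i$. The reactions are computed from
$$\binom u2\big[(u+1)_k+(u-1)_k-2(u)_k\big]=\binom k2\big[(u)_k+(k-2)(u)_{k-1}\big].$$
Thus
$$\partial_tm_n=H_nm_n+\beta\sum_{i<j}\Phi_{ij}\,(k_{x_i}-2)\,m_{n-1}\big(t,(x_l)_{l\ne j}\big).\tag{5.7}$$

**Condition (i).** Initially $m_n=\varphi^{\otimes n}$ on the lattice. Lemma 5.2 and induction bound $\|m_n\|_2$. The ordinary moment $\mathbb EU_t^{\otimes n}$ is a sum over partitions of $\{1,\dots,n\}$. A partition with $l$ blocks contributes $m_l$, placed on the set where coordinates agree within each block. This term has $L^2$ norm $\varepsilon^{n-l}\|m_l\|_2$. So (i) holds.

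**Condition (ii), with $b=0$.** The first identity follows from strong convergence of the discrete heat semigroup. Let $U^{(2)}(x,y)=U(x)U(y)-\mathbf 1_{x=y}U(x)$. For $n=2$ the source in (5.7) vanishes, so we have the exact duality
$$\mathbb E[\langle U_t^{(2)},F\rangle|\mathcal F_s]=\langle U_s^{(2)},e^{(t-s)H_2}F\rangle.\tag{5.8}$$
Moreover $\mathbb E|\langle U_t^{\otimes2}-U_t^{(2)},F\rangle|\le\varepsilon\|m_1\|_2\|F\|_2$. Lemma 5.1 and (4.1) give the second identity.

**Condition (iii).** Let $g_\varepsilon$ be the cell averages of $g$, and take $\tilde g_\varepsilon=\frac12\Delta g_\varepsilon$. The jumps of $M^\varepsilon$ are $O(\varepsilon^2)$. Its predictable bracket grows at rate at most
$$\langle U_t^{(2)},\beta\Phi_{12}|g_\varepsilon|^{\otimes2}\rangle+C\varepsilon^2\langle U_t,\mathbf 1_B\rangle,$$
where $B$ is a fixed bounded neighbourhood of the support of $g$. By (5.8), the conditional expectation of the first term, integrated over $[s,t]$, is at most $\langle U_s^{\otimes2},\bar F_{t-s}\rangle$. By (4.1) and (5.3), this is $O((t-s)^{1/2})$ in $L^4$. The second term contributes $O(t-s)$ in $L^4$.

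Proposition 4.1 and Theorem 1 now give convergence to $Y^\varphi$. ∎
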